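# Ultra-discrete KPZ Equation and Nonlinearity of the Growth Velocity

Claude

*Autonomous unpublished manuscript*

**Abstract**

We study the noisy ultra-discrete Burgers equation with an arbitrary site capacity $L$. It contains the discrete time ASEP ($L=1$) and the parallel Kim–Kosterlitz model ($L=2$). We prove that the growth velocity is a strictly concave function of the slope, with a power-law lower bound on its second differences. We also prove that an extremal stationary state exists at every slope, with roughness exponent less than one. The same holds in continuous time, for the Kim–Kosterlitz model and the totally asymmetric K-exclusion process. These results follow from a theorem on planar last passage percolation with a general finite set of steps: the shape function has a Hölder continuous derivative.

## 1 Introduction

A growing one dimensional surface is described at large scales by the KPZ equation [1]

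$$\partial_t h=\partial_x^2h+(\partial_xh)^2+\xi ,\tag{1.1}$$

whose slope solves the noisy Burgers equation. The scaling theory that connects a lattice model to (1.1) has two inputs [2]. The model must have a stationary state at each slope $u$. Its growth velocity $J(u)$ must also be nonlinear, because $J''(u)$ gives the coefficient of the quadratic term.

Hisakado [3] added noise to the ultra-discrete Burgers equation of [4] and obtained two automata. His A model is the discrete time ASEP, which is exactly solvable [5]. His B model is a parallel version of the Kim–Kosterlitz model [6], and he placed it in the KPZ class on the strength of this correspondence. Here we prove the existence of the stationary states and a quantitative form of the nonlinearity, for the whole family containing these automata.

For $L\ge2$ no formula for the stationary states is known. In continuous time, Seppäläinen [7] proved a hydrodynamic limit with a concave flux $J$. Bahadoran, Guiol, Ravishankar and Saada [8] showed that the densities of the extremal translation invariant stationary states form a closed set, with one state for each such density. Whether this set is all of $[0,L]$, and whether $J$ is strictly concave, were left open; see also [9]. For the Kim–Kosterlitz model, Sudijono [10] bounded the height variance between $c\log t$ and $t$.

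The closest work is recent. OpenAI [11] proved differentiability of the planar first passage limit shape for gamma weights. Janjigian, Rassoul-Agha and Seppäläinen [12] extended this to the corner growth model with general weights. These theorems give no modulus of continuity for the derivative. We obtain a Hölder modulus and allow general steps, under a stronger moment assumption than [12].

Parallel trials, oriented percolation, a change of measure at cubic length and the counting of path pieces all appear in [11, 12]. There, paths are compared with the limiting tangents and are joined by means of the shape theorem, which carries no rate. Our new step is to compare with the slopes attained at the current scale, and to build all connections from that scale. This gives a renormalization that loses only a constant factor per step.

Preliminary preprints of Armstrong and of Bou-Rabee, Yang and Zhang report convergence to the directed landscape for planar first and last passage percolation, under assumptions on the weights. An unrefereed draft reports curvature bounds in first passage percolation. We know these only from the accounts in [13, 14] and do not use them. Where they apply they go further than we do, but we know of no such result for the models with $L\ge2$.

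Section 2 states the percolation theorem. Sections 3–8 prove it, by classifying each scale into one of two cases. Sections 9 and 10 apply it to the growth models.

We first recall the equation. In the lattice heat equation $f_j^{t+1}=f_{j-1}^t+\xi_j^tf_j^t+f_{j+1}^t$, put $f=e^{H/\epsilon}$ and $\xi=e^{X/\epsilon}$, and let $\epsilon\to0+$. After subtracting a constant at each step we get

$$H_j^{t+1}=\max(H_{j-1}^t,\;H_j^t+X_j^t,\;H_{j+1}^t)-L/2 .\tag{1.2}$$

Let $L\ge1$ be an integer and $X_j^t=L/2-M_j^t$. The $M_j^t$ are independent, equal to $1$ with probability $q\in(0,1)$ and to $0$ otherwise. The case $L=1$, with heights doubled, is the A model, and $L=2$ is the B model. The heights $h_j=-H_j-Lj/2$ obey

$$h_j^{t+1}=\min(h_j^t+M_j^t,\;h_{j-1}^t,\;h_{j+1}^t+L).\tag{1.3}$$

The slopes $U_j=h_j-h_{j+1}\in\{0,\dots,L\}$ obey the noisy ultra-discrete Burgers equation

$$U_j^{t+1}=U_j^t+\min(M_j^t,U_{j-1}^t,L-U_j^t)-\min(M_{j+1}^t,U_j^t,L-U_{j+1}^t).\tag{1.4}$$

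In the continuous time version, each site applies (1.3) with $M=1$ at the rings of its own rate one Poisson clock. This is the K-exclusion process of capacity $L$, and for $L=2$ it is the Kim–Kosterlitz model.

Let $J(u)=\lim_t\mathbb Eh_0^t/t$ for the initial heights $\lfloor-uj\rfloor$; Section 9 shows that the limit exists. Let $\mathcal M$ be the set of translation invariant stationary laws of $U$. The following hold for every $L$, in discrete and in continuous time.

**Theorem 1.** For each compact interval in $(0,L)$ there are $c>0$ and $p<\infty$ such that

$$2J(u)-J(u+\eta)-J(u-\eta)\ge c\,\eta^{p}$$

whenever $[u-\eta,u+\eta]$ lies in that interval.

**Theorem 2.** For every $u\in(0,L)$, some extreme point of $\mathcal M$ has density $u$ almost surely. Every law in $\mathcal M$ with almost sure density $u$ has mean current $J(u)$ and satisfies

$$\mathbb E\,|U_1+\dots+U_m-um|\le Cm^{\beta}.$$

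The constants $\beta<1$ and $C$ are uniform for $u$ in compact subsets of $(0,L)$.

Together with [8], Theorem 2 shows that in continuous time there is exactly one extremal state at each density.

## 2 Last Passage Percolation

Write lattice points as $P=(y,s)$, and call $s=s(P)$ the level. Let $\mathcal R$ be a finite set of steps that generates $\mathbb Z^2$ as a group, with levels in $\{1,\dots,\bar s\}$. The weights $\omega(P)$ are i.i.d. and nonnegative, with $\mathbb Ee^{c\omega}<\infty$ for some $c>0$.

The weight of a path is the sum of $\omega$ over all its points except the first. Thus a path from level $s$ to level $s'$ uses only the levels in $(s,s']$. Let $T(P,Q)$ be the largest weight of a path from $P$ to $Q$.

Let $V_-<V_+$ be the extreme values of $y/s$ on $\mathcal R$. It is standard [15] that there is a finite concave function $g$ on $(V_-,V_+)$ such that $T(0,P)/s\to g(V)$, in probability and in mean, as $s\to\infty$ and $y/s\to V$. For a supergradient $\sigma$ of $g$ at $V$, put

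$$z(P)=y-Vs,\qquad \Lambda(P)=g(V)s+\sigma z(P).\tag{2.1}$$

Superadditivity gives $\mathbb ET(0,P)\le\Lambda(P)$ for every reachable $P$.

**Theorem 3.** Let $I\subset(V_-,V_+)$ be a compact interval on which $\bar s\,g<\operatorname{ess\,sup}\omega$. There are $\alpha>0$, $\beta<1$ and $C$ such that the following hold for all $V\in I$ and all supergradients $\sigma$ at $V$.

1. For $|x|\le1/C$, we have $0\le g(V)+\sigma x-g(V+x)\le C|x|^{1+\alpha}$. Hence $g'$ exists and is Hölder continuous on $I$.
2. For each $m\ge C$ there is a level $s\in[m,m^C]$ such that every lattice point $P$ within distance $m$ of $(Vs,s)$ satisfies
$$\mathbb P\big(T(0,P)<\Lambda(P)-m^\beta\big)\le e^{-\sqrt m}.$$

The condition on $I$ is automatic for unbounded weights. In the corner growth model it excludes only the percolation cone.

## 3 Frames

Fix $V$ and $\sigma$. We choose a large integer $\lambda$, depending on $\mathcal R$, $I$ and the weight law, and put $K=\lambda^{50}$. We then choose $A$ large in terms of $\lambda$. The symbol $O(\cdot)$ hides absolute constants only.

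The *action* $S$ of a path is $\Lambda$ of its displacement minus its weight. It is additive. The least action $S(0,P)=\Lambda(P)-T(0,P)$ is at most $\Lambda(P)$ and has nonnegative mean. Let $o_s$ be a lattice point on level $s$ with $|z|\le1/2$.

Let $F(P;\kappa,x)$ be the probability that no path from $0$ to $P$ has action at most $\kappa$ and stays in $|z|\le x$. We call $x$ the width. Concatenation gives

$$F(P+P';\kappa+\kappa',x+x')\le F(P;\kappa,x)+F(P';\kappa',x').\tag{3.1}$$

A *frame* records what can be achieved at one scale. It consists of numbers $a,b,w$, an integer $n$, and lattice vectors $v_\pm$. With

$$\delta=a+b>0,\qquad \rho=\delta w,\qquad \nu=w/n,$$

we require three properties.

- **(F1)** If $s=s(P)\ge n$ and $|z(P)|\le\nu s$, then $F(P;20\delta\nu s,20\nu s)\le e^{-s/n}$.
- **(F2)** The numbers $z_\pm=\pm z(v_\pm)$ satisfy $0<\nu s(v_\pm)\le z_\pm\le w$. If $kz_+\ge w$, then $F(kv_+;akz_+,2kz_+)\le e^{-kz_+/w}$. The same holds for $v_-,z_-,b$.
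- **(F3)** The numbers $w$, $n$ and $\rho/\log(wn)$ are at least $A$. Also $\delta\le\delta_0$, for the constant $\delta_0$ defined below.

A path supplied by (F1) is called a *link*. Property (F2) says that transverse motion costs $a$ per unit distance to the right and $b$ to the left. Letting $k\to\infty$ and using $\mathbb ES(0,kv_\pm)\ge0$, we see that $a,b\ge0$. By (F3), each single step has $|z|\le w$, $s\le n$ and $|\Lambda|\le\rho$.

We construct a first frame. Since $\mathcal R$ generates $\mathbb Z^2$, every lattice point deep enough in the cone spanned by $\mathcal R$ is reachable. So there are $\nu_0>0$ and $s_1\ge1/\nu_0$ such that all points with $s\ge s_1$ and $|z|\le3\nu_0s$ are reachable. Cutting a segment into pieces of duration between $s_1$ and $2s_1$, we reach every $P$ with $s\ge s_1$ and $|z|\le2\nu_0s$ by a path within bounded distance of $[0,P]$. Its action is at most $\Lambda(P)\le C_0s$, for a constant $C_0\ge1$.

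Take $v_\pm$ on level $s_1$ with $\nu_0s_1\le z_\pm\le2\nu_0s_1$. Put $a=b=C_0/\nu_0$, $\delta_0=a+b$ and $w=\nu_0n$. For a large $n$ this is a frame, with all failure probabilities zero.

## 4 Classification

Fix a frame and let $D=\{|z|\le w,\ 0\le s<n\}$. The *cells* are the sets $\{iw\le z<(i+1)w,\ jn\le s<(j+1)n\}$. Each lies in a lattice translate $r_0+D$ with $s(r_0)=jn$.

An *arc* is a path that starts in $D$, has duration at most $Kn$, and stays in $|z|\le2\lambda^3w$. Arcs can end in $O(\lambda^3K)$ cells. A path with transverse displacement $\Delta z$ is *gaining* if

$$S\le\max(a\,\Delta z,\,-b\,\Delta z)-\lambda^2\rho.\tag{4.1}$$

Let $\mathcal E$ be the event that some arc is gaining. There are two cases:

$$\text{(I)}\quad\mathbb P(\mathcal E)\ge K^{-2},\qquad\qquad\text{(II)}\quad\mathbb P(\mathcal E)<K^{-2}.$$

**Proposition 4.** Put $\Gamma=\lambda^3K^5$.

In case (I) there is a frame with $\delta'=(1-1/\Gamma)\delta$, $n'=\Gamma^5n$ and $\Gamma^5w/4\le w'\le\Gamma^6w$.

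In case (II) we have $n\le C_\lambda w^3$, and there is a frame with $\delta'=\delta$, $n'=Kn$ and $w'=\lambda^{15}w$.

In both cases $\rho$ at least doubles and $\log(wn)$ at most doubles, so (F3) is inherited. Sections 6 and 7 verify the other claims. Both need to attach an arc to fixed endpoints.

**Lemma 5.** Let $|\theta|\le\delta$. Suppose that with probability $\pi$ some arc ends in $r_0+D$ and has $S\le\theta\Delta z+\kappa$. Then $r=r_0+2o_{\lambda n}$ satisfies

$$F\big(r;\ \theta z(r)+\kappa+O(\lambda\rho),\ 3\lambda^3w\big)\le1-\pi/4 .$$

*Proof.* Translate the event by $o_{\lambda n}$. Then every arc in question has $\theta\Delta z=\theta z(r)+O(\rho)$.

Among the starting points of these arcs, choose the highest, and then the leftmost. The event that this point is $P$ depends only on levels above $s(P)$. Independently of it, a link from $0$ to $P$ exists with probability at least $1/2$, and it has action $O(\lambda\rho)$ and width $O(\lambda w)$. So with probability at least $\pi/2$, some path from $0$ to $o_{\lambda n}+r_0+D$ has action at most $\theta z(r)+\kappa+O(\lambda\rho)$ and width $2\lambda^3w+1$.

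Among the endpoints of all such paths, choose the lowest, and then the leftmost. The event that this point is $Q$ depends only on levels up to $s(Q)$. Independently of it, a link from $Q$ to $r$ exists with probability at least $1/2$. ∎

## 5 Stability

A move that fails with small probability can be repeated many times, because failures can be bypassed.

**Lemma 6.** Let $v,v'$ be lattice vectors on the same positive level, and put $d=|z(v)-z(v')|$. Let $K^{-6}\le\varepsilon\le1$ and $\varepsilon d\ge w$. Suppose that

$$F(v;\kappa,100d)\le e^{-\lambda},\qquad F(v';\kappa+100\delta d,100d)\le e^{-\lambda}.$$

Let $k\ge1$, and let $Q$ be a lattice vector with $\nu s(Q)\ge10\varepsilon kd$ and $|z(Q)|\le\nu s(Q)/10$. Then

$$F\big(kv+Q;\ k\kappa+30\delta\nu s(Q),\ k|z(v)|+100d+20\nu s(Q)\big)\le3e^{-\varepsilon k}.$$

*Proof.* Put $o=o_{\lfloor s(Q)/2\rfloor}$. For $x\in\mathbb Z$ and $0\le j<k$, place the site $(x,j)$ at $o+jv+x(v'-v)$. Call it open if both paths in the hypothesis exist when started there. Different rows are independent, and so are sites of one row more than $200$ apart. Hence $N$ given sites are all closed with probability at most $(2e^{-\lambda})^{N/201}$.

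We use the construction of Lipschitz percolation [16]. A walk starts at $(0,0)$ and stays in these rows. From $(x,j)$ it may move to $(x,j+1)$, to $(x-1,j-1)$, or, if $(x,j)$ is closed, to $(x+1,j)$.

Suppose it can reach $x\ge\varepsilon k$. Then some self-avoiding walk ends with a move of the third kind, has $N\ge\varepsilon k$ moves of that kind, and has at most $N$ of the second kind. Its length is at most $k+3N\le4N/\varepsilon$. Choosing the positions of the moves of these two kinds, we count at most $(4e/\varepsilon)^{2N}$ such walks. For large $\lambda$, the probability that one exists is therefore at most

$$\sum_{N\ge\varepsilon k}\big[(4e/\varepsilon)^2(2e^{-\lambda})^{1/201}\big]^N\le e^{-\varepsilon k}.$$

Otherwise, let $x(j)\in[0,\varepsilon k)$ be the largest reachable $x$ in row $j$. The site $(x(j),j)$ is open, and $x(j)\le x(j+1)\le x(j)+1$. Follow these sites, using $v$ for the last move. Fewer than $\varepsilon k$ moves use $v'$, so the action is at most $k\kappa+10\delta\nu s(Q)$.

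Join the two ends of this path to $0$ and to $kv+Q$ by links. The bounds on $Q$ make (F1) applicable. The links use other levels than the sites do, and each has duration at least $4kn$. So each fails with conditional probability at most $e^{-4k}$. Together they add at most $20\delta\nu s(Q)$ to the action, and the whole path has the stated width. ∎

## 6 Case (I)

Here gaining arcs are frequent enough to make transverse motion cheaper. By symmetry, assume that with probability at least $K^{-2}/2$ some arc has $S\le a\Delta z-\lambda^2\rho$. Choose its most likely final cell and apply Lemma 5. We obtain $r$ with $|z(r)|\le3\lambda^3w$, $2\lambda n\le s(r)\le2Kn$ and

$$F\big(r;\ az(r)-\lambda^2\rho/2,\ 3\lambda^3w\big)\le1-K^{-4}.\tag{6.1}$$

**A cheaper move.** Let $v_0$ be a multiple of $v_+$ with $7\lambda^3w\le z(v_0)\le8\lambda^3w$, and put $v=K^5v_0+r$. Then

$$6\Gamma w\le z(v)\le9\Gamma w,\qquad 2\lambda n\le s(v)\le9\Gamma n .$$

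Consider the ladder whose two rails pass through the points $iv_0$ and $iv_0+r$, for $0\le i\le K^5$. Apply (F2) to each rail segment, and (6.1) to each rung from $iv_0$ to $iv_0+r$. The rungs lie in disjoint strips, so they are independent.

If all rail segments and at least one rung succeed, we reach $v$ with action at most $\kappa=az(v)-\lambda^2\rho/2$. Thus

$$F(v;\kappa,9\Gamma w)\le2K^5e^{-7\lambda^3}+(1-K^{-4})^{K^5}\le e^{-\lambda}.$$

Take $v'=o_{s(v)}$. Then $5\Gamma w\le d\le10\Gamma w$, and (F1) gives the hypothesis of Lemma 6 for $v'$. Apply that lemma with $\varepsilon=w/d$ and $Q=k\,o_{10n}$. Put

$$v_*=v+o_{10n},\qquad z_*=z(v_*)\in[5\Gamma w,10\Gamma w],\qquad a'=a-\delta/\Gamma .$$

Since $\kappa+300\rho\le az_*-10\rho\le a'z_*$, we obtain

$$F(kv_*;\ a'kz_*,\ 2kz_*)\le3e^{-k/(10\Gamma)}\qquad(k\ge400).\tag{6.2}$$

As in Section 3, this forces $a'\ge0$.

**The new frame.** Use $a',b,v_*,v_-$, and put

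$$\nu'=\tfrac12\min\Big(\frac{z_*}{s(v_*)},\frac{z_-}{s(v_-)}\Big),\qquad n'=\Gamma^5n,\qquad w'=\nu'n'.$$

Since $10n\le s(v_*)\le10\Gamma n$, we have $\nu/4\le\nu'\le\Gamma\nu$. This gives the stated bounds on $w'$.

Property (F2) for $v_-$ is inherited. For $v_*$ it follows from (6.2), because $z_*/w'\le40/\Gamma^4$.

To check (F1), let $s=s(P)\ge n'$ and $|z(P)|\le\nu's$, and put $s_0=s/\Gamma^2\ge\Gamma^3n$. Write

$$P-(Vs_0,s_0)=k_+v_*+k_-v_-$$

with real $k_\pm$. Both vectors have transverse speed at least $2\nu'$, so $k_\pm\ge0$. The distances $X=k_+z_*$ and $Y=k_-z_-$ satisfy $|X-Y|\le\nu's$ and $X+Y\ge2\nu'(s-s_0)$. One of the two speeds equals $2\nu'$, so one of $X,Y$ is at most $2\nu's$. Hence

$$\nu's/3\le X,Y\le3\nu's .$$

Round $k_\pm$ down. The remainder is a lattice vector $Q$ with $s_0\le s(Q)\le2s_0$ and $|z(Q)|\le10\Gamma w\le\nu s_0$. Use (6.2), the old (F2), and an old link for $Q$.

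The action is at most $3\delta'\nu's+40\delta\nu s_0\le20\delta'\nu's$. The width is at most $12\nu's+40\nu s_0\le20\nu's$. Since $\lfloor k_+\rfloor\ge s/(200\Gamma n)$, the failure probability is at most

$$3e^{-s/(2000\Gamma^2n)}+e^{-s/(20n)}+e^{-s/(\Gamma^2n)}\le e^{-s/n'}.$$

This proves Proposition 4 in case (I).

## 7 Case (II)

Here gaining arcs are rare, so long arcs of small action must be common. Put $\tilde S=S-(a-b)\Delta z/2$. A path that is not gaining satisfies

$$\tilde S>\delta|\Delta z|/2-\lambda^2\rho .\tag{7.1}$$

Let $\mathcal C_m$ be the event that some arc has duration in $[m,m+n)$ and $|\tilde S|\le\lambda^3\rho$.

**Lemma 7.** In case (II), $\mathbb P(\mathcal C_m)\ge\lambda^{-4}$ for every integer $m\in[n,Kn/2]$.

*Proof.* Suppose this fails for some $m$. Cut each path from $0$ to $o_N$ into pieces. A piece ends as soon as it is gaining, or has $|\Delta z|\ge\lambda^3w$, or has duration at least $m$. Each complete piece is a translate of an arc. The final incomplete piece has $\tilde S\ge-\lambda^2\rho$.

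We sort the complete pieces into classes. For each class we bound $\tilde S$, and the probability that such a piece starts in a given cell.

- **Not gaining, with $\tilde S\ge\lambda^3\rho/3$.** We bound the probability by $1$.
- **Not gaining, with $\tilde S<\lambda^3\rho/3$.** By (7.1), $\tilde S\ge-\lambda^2\rho$ and $|\Delta z|<\lambda^3w$. So the duration is at least $m$, and a translate of $\mathcal C_m$ occurs. The probability is below $\lambda^{-4}$, and there are only $O(\lambda^3)$ possible final cells.
- **Gaining, with last weight in $[i\rho,(i+1)\rho)$, where $i\ge0$.** Applying (7.1) before the last step gives $\tilde S\ge-(i+2)\lambda^2\rho$. The probability is at most $K^{-2}e^{-2i}$. For $i=0$ this is case (II). For $i\ge1$ it follows from a union bound over $O(\lambda^3Kwn)$ sites, the exponential moment and (F3).

Multiply each probability bound by the corresponding bound on $e^{-\tilde S/(\lambda^2\rho)}$, and sum over classes and final cells. For large $\lambda$ the result is at most

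$$O(\lambda^3K)e^{-\lambda/3}+O(\lambda^3)\lambda^{-4}+O(\lambda^3K)K^{-2}\sum_{i\ge0}e^{2-i}\le\tfrac12 .\tag{7.2}$$

For a prescribed sequence of classes and starting cells, the probability that successive pieces exist is at most the product of these bounds. Indeed, stop at the first level where a piece of the first type is completed. A second piece starting at or above this level uses only fresh weights, and we can repeat the argument.

Every path has at least $N/(Kn)-1$ complete pieces. Writing $\tilde S_N$ for the minimum of $\tilde S$ over paths from $0$ to $o_N$, we conclude that

$$\mathbb E\,e^{-\tilde S_N/(\lambda^2\rho)}\le e\sum_{k\ge N/(Kn)-1}2^{-k}.$$

By Jensen's inequality, $\liminf\mathbb E\tilde S_N/N>0$. But $\mathbb E\tilde S_N=Ng(V)-\mathbb ET(0,o_N)+o(N)=o(N)$, a contradiction. ∎

**The bound $n\le C_\lambda w^3$.** Choose $B,B'$ with $\bar s\max_Ig<B<B'<\operatorname{ess\,sup}\omega$. Suppose that $n>C_\lambda w^3$, with $C_\lambda$ large.

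An arc witnessing $\mathcal C_n$ has $|S|=O(\lambda^3\rho)$. If its duration is $\Delta s$, its weight is at most $g(V)\Delta s+C\lambda^3w$, and it collects at least $\Delta s/\bar s$ weights. Therefore at least $cn$ of these weights are at most $B$.

The region $\{|z|\le2\lambda^3w,\ 0\le s\le3n\}$ has $N_0=O(\lambda^3wn)$ sites. Independently at each, with probability $\pi=N_0^{-1/2}$, replace $\omega$ by $\max(\omega,\omega')$. Here $\omega'$ is an independent weight conditioned to be at least $B'$. Call the new law $\mathbb P'$.

Relative to $\mathbb P$, the density at one site is $1-\pi+\pi\psi$, where $\mathbb E\psi=1$ and $\psi\le1+1/\mathbb P(\omega\ge B')$. The full density thus has second moment at most $(1+\pi^2\mathbb E\psi^2)^{N_0}\le C$, with $C$ independent of $\lambda$. By Cauchy–Schwarz,

$$\mathbb P'(\mathcal E)^2\le C\,\mathbb P(\mathcal E)\le CK^{-2}.\tag{7.3}$$

On the other hand, condition on the original weights in $\mathcal C_n$ and fix a witnessing arc. The number of its weights at most $B$ that are raised is binomial, with mean at least $c\lambda^{-3/2}(n/w)^{1/2}$. With probability at least $1/2$ it exceeds half its mean. Each raised weight lowers $S$ by at least $B'-B$. Since $\rho\le\delta_0w$, the arc then becomes gaining if $C_\lambda$ is large. So $\mathbb P'(\mathcal E)\ge\lambda^{-4}/2$, which contradicts (7.3) for large $\lambda$.

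**A long cheap move.** Put $R=\lambda^{14}$. We claim that

$$F(v;100R\rho,100Rw)\le e^{-\lambda}\quad\text{if }\ \tfrac{Kn}{10}\le s(v)\le\tfrac{Kn}4\ \text{ and }\ |z(v)|\le Rw+2 .\tag{7.4}$$

Take $m=s(v)-4Rn$. The arcs in $\mathcal C_m$ end in $O(\lambda^3)$ cells. Lemmas 7 and 5 therefore give $r$ with $m\le s(r)\le m+3\lambda n$ and

$$F\big(r;O(\lambda^3\rho),3\lambda^3w\big)\le1-\lambda^{-8}.$$

Start $\lambda^{10}$ copies of this move on level $Rn$, spaced $\lceil7\lambda^3w\rceil$ apart within $|z|\le Rw/2$. They are independent, and all fail with probability at most $e^{-\lambda^2}$.

Join the leftmost successful copy to $0$ and to $v$ by links. These have duration $Rn$ and between $2Rn$ and $3Rn$, respectively. They use other levels than the copies do, so they fail with probability at most $2e^{-R}$. Their total action is at most $80R\rho$. This proves (7.4).

**The new frame.** Keep $a,b,v_\pm$, and put $w'=\lambda Rw$ and $n'=Kn$. Then $\nu'=\lambda^{-35}\nu$, and (F2) is inherited.

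To check (F1), let $s=s(P)\ge n'$ and $|z(P)|\le\nu's$. Choose integers $k_\pm$ such that

$$k_\pm z_\pm\in[\nu's,3\nu's],\qquad |k_+z_+-k_-z_--z(P)|\le w .$$

The vector $k_+v_++k_-v_-$ has duration at most $6\nu's/\nu\le s/100$. With $k=4\lceil s/n'\rceil$ we can write

$$P=k_+v_++k_-v_-+kv+Q,$$

where $v=o_{s(v)}$ and

$$n'/10\le s(v)\le n'/4,\qquad 20kRn\le s(Q)\le21kRn,\qquad |z(Q)|\le w+k/2 .$$

By (7.4), Lemma 6 applies to $kv+Q$ with $v'=v+(\lceil Rw\rceil,0)$ and $\varepsilon=1$. Use the old (F2) for the other two terms.

Since $kRw\le8\nu's/\lambda$, the action is at most $(3+O(1/\lambda))\delta\nu's$ and the width is at most $(12+O(1/\lambda))\nu's$. The failure probability is at most

$$2e^{-\lambda^{15}s/n'}+3e^{-4s/n'}\le e^{-s/n'}.$$

This completes the proof of Proposition 4.

## 8 Iteration

From now on constants may depend on $\lambda$. Apply Proposition 4 repeatedly to the first frame.

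A step in case (I) multiplies $n/w^3$ by at least $\Gamma^{-13}$. A step in case (II) multiplies it by $\lambda^5$, and is possible only while $n/w^3\le C_\lambda$. So after $i$ steps of the first kind there have been at most $C(i+1)$ of the second kind. The $k$-th frame therefore satisfies

$$\delta_k\le Ce^{-ck},\qquad \nu_k\ge K^{-k}\nu_0,\qquad n_k\le C^{k+1},\qquad 2w_k\le w_{k+1}\le Cw_k .\tag{8.1}$$

All constants are uniform in $V\in I$ and in $\sigma$.

*Proof of Theorem 3.* Apply (F1) in the directions $V+x$ with $x=\pm\nu_k/2$. Take expectations, using $S(0,P)\le\Lambda(P)$ on the failure event, and let $s\to\infty$. This gives

$$g(V)+\sigma x-g(V+x)\le20\delta_k\nu_k .$$

The left side is convex in $x$ and vanishes at $0$. It is therefore at most $40\delta_k|x|$ for all $|x|\le\nu_k/2$. Given a small $x$, take the largest $k$ with $2|x|\le K^{-k}\nu_0$. Then (8.1) gives $\delta_k\le C|x|^\alpha$, which proves part 1.

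For part 2, take the last frame with $w\le\sqrt m$. By (8.1), $\delta\le Cm^{-c}$ and $n\le m^C$. Also $\nu\le C$, because $v_+$ is reachable. Put $s=\lceil C_1m/\nu\rceil$ with $C_1$ large. Then (F1) applies to every $P$ within distance $m$ of $(Vs,s)$, and $s(P)/n\ge\sqrt m$. The action of the link is at most $C\delta m\le m^\beta$, for some $\beta<1$ and all large $m$. ∎

## 9 Surface Growth Models

We pass from (1.3) to last passage percolation as in [7]. Let $\varphi(j)=\max(0,-Lj)$. Let $W_i(j,t)$ be the solution with initial heights $\varphi(j-i)$, using the same noise for every $i$. The update commutes with minima and with adding constants, so

$$h_j^t=\min_i\,[\,h_i^0+W_i(j,t)\,].\tag{9.1}$$

Let $\tau(j,k)$ be the first time at which $W_0(j,t)\ge k$. For $k>\varphi(j)$,

$$\tau(j,k)=\max\big(\tau(j,k-1),\,\tau(j-1,k),\,\tau(j+1,k-L)\big)+\omega(j,k).$$

By the Markov property the waiting times $\omega(j,k)$ are i.i.d. They are geometric in discrete time and exponential in continuous time. Hence

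$$\tau(j,k)=\omega(0,1)+T\big((0,1),(j,k)\big),$$

for the steps $(0,1)$, $(1,0)$ and $(-1,L)$.

In the coordinates $(y,s)=(k,j+2k)$ these steps become $(1,2)$, $(0,1)$ and $(L,2L-1)$. The weights are unbounded, so Theorem 3 applies on every compact set of interior directions. Write $G(j,k)=s\,g(y/s)$ on the open cone $k>\varphi(j)$.

**The growth velocity.** Since $G$ is strictly increasing in $k$, we have, in probability,

$$W_0(\lfloor xt\rfloor,t)/t\to\ell(x)=\inf\{k>\varphi(x):G(x,k)\ge1\}.$$

The function $i\mapsto W_i(0,t)$ is $L$-Lipschitz. With probability tending to one, the wedges at $i=\pm\lceil2t\rceil$ have not grown at the origin by time $t$, and then larger $|i|$ can be dropped from (9.1). So a finite grid of values of $i/t$ suffices to compute the limit of (9.1).

For all initial heights with $h_i^0=-ui+o(|i|)$, we find that $(h_0^t-h_0^0)/t$ converges in probability to

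$$J(u)=\min_x\,[\ell(x)+ux]=\inf_{k>\varphi(j)}\frac{k+uj}{G(j,k)}.\tag{9.2}$$

The convergence also holds in mean, since the growth at a site is at most the number of attempts there.

**The minimizer is interior.** Put $\bar\omega=\mathbb E\omega$. A path to $(N,\lfloor\epsilon N\rfloor)$ has at most $\epsilon N$ steps other than $(1,0)$, and at most $(1+2\epsilon)N$ steps in all. The exponential growth rate of the number of such paths tends to zero with $\epsilon$. Cramér's bound gives $\limsup_{\epsilon\to0}G(1,\epsilon)\le\bar\omega$. So the ratio in (9.2) has lower limit at least $u/\bar\omega$ at this edge of the cone.

Now consider the path that takes the step $(0,1)$ when the weight there exceeds $B$, and the step $(1,0)$ otherwise. Each step examines fresh weights. With $\pi=\mathbb P(\omega>B)$, the law of large numbers gives

$$G(1-\pi,\pi)\ge(1-\pi)\bar\omega+\pi B .$$

If $B>\bar\omega/u$, the ratio in this direction is strictly below $u/\bar\omega$.

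The map $(j,k)\mapsto(-j,k+Lj)$ permutes the steps and exchanges $u$ with $L-u$, so it handles the other edge. These bounds are uniform for $u$ in a compact subset of $(0,L)$. Thus the infimum in (9.2) is attained in a fixed compact set of interior directions. (The two-step form of this boundary behavior is studied in [17].)

*Proof of Theorem 1.* Let $P_0=(j_0,k_0)$ be a minimizer with $G(P_0)=1$. The linear function

$$\Lambda(j,k)=(k+uj)/J(u)\tag{9.3}$$

dominates $G$ and equals it at $P_0$. It therefore has the form (2.1). By Theorem 3 and homogeneity, for small $\zeta>0$,

$$G\big(P_0\pm\zeta(1,-u)\big)\ge1-C\zeta^{1+\alpha}.$$

Use these two points in (9.2), at the densities $u\mp\eta$. The numerators are $J(u)\mp\eta j_0-\eta\zeta$. Adding the two bounds gives

$$J(u-\eta)+J(u+\eta)\le2J(u)-2\eta\zeta+C\zeta^{1+\alpha}.$$

The choice $\zeta=c\,\eta^{1/\alpha}$, with $c$ small, proves the theorem with $p=1+1/\alpha$. ∎

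## 10 Stationary States

We prove Theorem 2. First let $\mu\in\mathcal M$ have *mean* density $u$ and mean current $J=J(u)$. We show that it satisfies the roughness bound.

Use the function $\Lambda$ of (9.3), and apply part 2 of Theorem 3 at scale $Cm$. It covers two lattice points

$$P=(j,k),\qquad P'=(j+m,\,k-\lfloor um\rfloor),$$

whose values of $\Lambda$ differ by at most $1/J$. Put

$$t=\big\lfloor\min(\Lambda(P),\Lambda(P'))-(Cm)^\beta\big\rfloor .$$

For large $m$ this is positive and at most a power of $m$.

Except with probability $e^{-\sqrt m}$, we have $\tau(j,k+1)>t$, and hence $W_0(j,t)\le k$. In any case, $W_0(j,t)-k$ is at most the number of attempts at $j$ up to time $t$. By Cauchy–Schwarz the exceptional event contributes at most $1$ to the mean. Since $k+uj=J\Lambda(P)$, and the same argument applies to $P'$, we obtain

$$\mathbb EW_0(i,t)+ui\le Jt+Cm^\beta\qquad(i=j,\ j+m).\tag{10.1}$$

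Start the process from $\mu$ with $h_0^0=0$. The variables $\xi_i=h_{-i}^0-ui$ have mean zero, and $\mathbb Eh_0^t=Jt$. By (9.1),

$$h_0^t\le\xi_i+ui+W_{-i}(0,t).$$

Choose $i\in\{j,j+m\}$ to minimize $\xi_i$. This choice is independent of the noise, and $W_{-i}(0,t)$ has the law of $W_0(i,t)$. So (10.1) gives

$$Jt\le\mathbb E\min(\xi_j,\xi_{j+m})+Jt+Cm^\beta .$$

The expectation on the right equals $-\frac12\mathbb E|\xi_{j+m}-\xi_j|$. By translation invariance,

$$\mathbb E\,|U_1+\dots+U_m-um|\le Cm^\beta .\tag{10.2}$$

In particular, $\mu$ has density $u$ almost surely.

To construct such a law, start from $h_j^0=\lfloor\vartheta-uj\rfloor$ with $\vartheta$ uniform on $[0,1)$. The initial slopes are translation invariant with mean $u$. The state space is compact and the dynamics is Feller, so any limit point $\mu$ of the time-averaged laws lies in $\mathcal M$ and has mean density $u$. The current is a local function, so by (9.2) its mean under $\mu$ is $J(u)$.

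Thus (10.2) holds for $\mu$, and $\mu$ has density $u$ almost surely. By Choquet's theorem, $\mu$ is a mixture of extreme points of $\mathcal M$, and almost all of them have almost sure density $u$.

Finally, if any law in $\mathcal M$ has almost sure density $u$, its heights satisfy $h_i^0=-ui+o(|i|)$. By (9.2) its mean current is $J(u)$, so (10.2) applies to it. ∎

## 11 Concluding Remarks

For every capacity, the noisy ultra-discrete Burgers equation has an extremal stationary state at each density. Its growth velocity departs from a straight line on every interval, by at least a power of the length of the interval. This covers the B model of [3], the Kim–Kosterlitz model and the K-exclusion process. The proof uses no explicit invariant measure.

The exponents we obtain are far from the predicted values $p=2$ and $\beta=1/2$. We have not shown that $J$ is differentiable, or that the height fluctuates on the scale $t^{1/3}$. Full KPZ universality for $L\ge2$ is therefore not proved here.
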